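\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\rk}{\operatorname{rank}}

\begin{document}

\title{Plabic links, rulings, and Legendrian invariance of cluster structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

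\begin{abstract}
We prove that the cluster structure on a type $A$ braid variety is an invariant of the associated Legendrian link.

First, we show that every Legendrian isotopy between two such links matches their cluster variables and clusters. In particular, two reduced plabic graphs or plabic fences with Legendrian isotopic links have mutation equivalent quivers, up to reversing the arrows in connected components.

Second, we show that every oriented decomposable Lagrangian filling of such a link gives a cluster, and that decomposable cobordisms act by freezing cluster variables. Both results come from a statement about arbitrary front diagrams: the open stratum of the ruling decomposition is always a cluster chart.
\end{abstract}

\maketitle

\section{Introduction}

Cluster algebras enter knot theory through the moduli spaces of Legendrian links. Shende--Treumann--Williams--Zaslow~\cite{STWZ} built cluster charts on these spaces from plabic graphs, and Fomin--Pylyavskyy--Shustin--Thurston~\cite{FPST} compared quiver mutation with isotopy of algebraic links. Cluster structures are now known on double Bott--Samelson cells~\cite{SW} and on all braid varieties~\cite{CGGLSS,GLSBS,GLSB}. Galashin and Lam~\cite{GL} studied the link $L_G$ and the quiver $Q_G$ of a plabic graph $G$. For reduced graphs and for plabic fences, they computed the point count of the cluster variety of $Q_G$ from the HOMFLY polynomial of $L_G$. Thus one numerical invariant of the cluster algebra depends only on the link. In the other direction, Casals~\cite{Cas} recovered the torsion part of the Alexander module of a fence link from the mutation class of its quiver.

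This paper asks whether the cluster algebra itself depends only on the Legendrian link. Each of the constructions above starts from a diagram of a special kind. The underlying variety is a Legendrian invariant up to trivial factors, but this does not answer the question, because one variety can carry inequivalent cluster structures~\cite{Zhou}. Invariance has been established for isotopies that stay within a family of special diagrams, such as square moves, braid moves and cyclic rotations~\cite{STWZ,GSW,CGGLSS,CW}. A general isotopy passes through fronts that have no evident quiver.

Our first result (Theorem~\ref{thm:isotopy}) is invariance under all Legendrian isotopies, for the links of all type $A$ braid varieties. These include positroid links and closures of positive braids. Our second result (Corollary~\ref{cor:fillings}) is that every oriented decomposable filling of such a link gives a cluster. This bears on the conjectural classification of Lagrangian fillings by seeds, discussed in~\cite{CG}.

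The proof attaches a cluster to \emph{every} front of the link. The variety of a front is stratified by normal rulings~\cite{HR}. We show that a Reidemeister move changes at most one divisor in the complement of the open stratum. We then show that the only way to replace one boundary divisor of a cluster chart, and to obtain a torus times an affine space again, is to mutate.

\section{Main results}

All links are oriented, and all varieties are reduced and defined over $\C$. A \emph{trivial factor} is a variety of the form $\C^a\times(\C^*)^b$.

\subsection{Fronts and their varieties}\label{sec:fronts}
Let $D$ be a front diagram whose cusps and crossings, called \emph{events}, have distinct $x$-coordinates. A \emph{slice} is a vertical line between two consecutive events, or beyond all of them. The strands on a slice are numbered $1,\dots,N$ from bottom to top. A strand is \emph{even} if it points right and \emph{odd} if it points left.

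A \emph{complex} on a slice is the $\Z/2$-graded space $V$ with basis $e_1,\dots,e_N$ indexed by the strands, together with an odd acyclic differential $d$ satisfying
\[
dF_j\subset F_{j-1},\qquad\text{where } F_j:=\langle e_1,\dots,e_j\rangle .
\]
We write $d_{ij}$ for the coefficient of $e_i$ in $de_j$. Start from the zero complex on the far left, and pass each event on strands $k,k+1$ as follows.
\begin{enumerate}
\item[(L)] At a left cusp, add a direct summand $\langle e_k,e_{k+1}\rangle$ with $de_{k+1}=e_k$.
\item[(C)] At a crossing, require $d_{k,k+1}=0$. Choose a parameter $z\in\C$, with $z=0$ if the two strands have different parity. Keep $d$, and replace the basis vectors $(e_k,e_{k+1})$ by $(e_{k+1}+ze_k,\,e_k)$.
\item[(R)] At a right cusp, require $d_{k,k+1}\neq0$. Pass to the quotient by $\langle e_{k+1},de_{k+1}\rangle$, with basis the images of the $e_i$ for $i\neq k,k+1$.
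\end{enumerate}
Let $X(D)$ be the affine variety of all choices of parameters that meet the requirements. This is the description of the $\Z/2$-graded augmentation variety by Morse complex sequences~\cite{HR}. We use only the definition just given.

Every complex has a \emph{barcode}, which is a pairing of the strands; see Lemma~\ref{lem:barcode}. Fixing the barcodes on all slices decomposes $X(D)$ into finitely many locally closed \emph{strata}. These are the ruling strata of Henry--Rutherford~\cite{HR}. If $X(D)$ is irreducible, exactly one stratum is open and dense, and we denote it by $T(D)$.

\begin{example}\label{ex:Hopf}
Our running example is a front of the Hopf link. Two nested left cusps create strands $b_1,b_2,t_1,t_2$ with $dt_1=b_2$ and $dt_2=b_1$. The top two strands cross with parameter $x$, the bottom two cross with parameter $y$, and two nested right cusps close the front. After both crossings, $dt_1=xb_1+(1-xy)b_2$ in the new basis, so $X(D)=\{xy\neq1\}$. If the top crossing is drawn first, then $T(D)=\{x\neq0\}$. If the bottom crossing is drawn first, then $T(D)=\{y\neq0\}$. These are the two cluster charts for the exchange relation $xy=1+f$, with frozen variable $f=xy-1$.
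\end{example}

\subsection{Legendrian invariance}
Cluster algebras are taken over $\C$, with frozen variables inverted. Let $\Acal$ be a cluster algebra and $H$ a trivial factor. A \emph{cluster chart} of $\Spec\Acal\times H$ is an open set $\{x_1\cdots x_n\neq0\}$, where $x_1,\dots,x_n$ are the mutable variables of a seed.

\begin{definition}
A \emph{cluster front} is a front $D$ together with an identification of $\C[X(D)]$ with a factorial cluster algebra, defined by an ice quiver of full rank, such that $T(D)$ is a cluster chart. We write $Q(D)$ for the mutable part of the quiver of this chart.
\end{definition}

The main examples come from braids. Let $\beta$ be a positive braid word on $m$ strands whose Demazure product is the longest permutation $w_0$. Define a front $D_\beta$ as follows. Nested left cusps create odd strands $b_1,\dots,b_m$ lying below even strands $t_1,\dots,t_m$. The even strands then cross according to $\beta$. Next, each $t_i$ moves down across $b_m,\dots,b_{i+1}$, and finally a right cusp joins $b_i$ to $t_i$ for each $i$. The resulting Legendrian link $\Lambda_\beta$ is the $(-1)$-closure of $\beta\Delta$, where $\Delta$ is the half twist. For $\beta=\gamma\Delta$, it is the rainbow closure of the positive braid $\gamma$.

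\begin{proposition}\label{prop:braid}
The variety $X(D_\beta)$ is the braid variety $X(\beta)$. With the cluster structure of~\cite{CGGLSS,GLSB}, the front $D_\beta$ is a cluster front.
\end{proposition}

We say that two quivers \emph{agree up to reversal} if one is obtained from the other by reversing all arrows in some of its connected components. Such a reversal does not change cluster variables or clusters. Two fronts of the same Legendrian link are connected by the elementary moves listed in Section~\ref{sec:moves}.

\begin{theorem}\label{thm:isotopy}
Let $D$ and $D'$ be cluster fronts of Legendrian isotopic links. Every sequence of moves from $D$ to $D'$ induces an isomorphism
\[
X(D')\times H'\cong X(D)\times H,
\]
for some trivial factors $H,H'$, that matches the mutable cluster variables up to units and matches the clusters. In particular, $Q(D)$ and $Q(D')$ are mutation equivalent up to reversal.
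\end{theorem}

The theorem applies to $D_\beta$ and $D_{\beta'}$ even when the two braids have different numbers of strands. Taking $D=D'$, we see that every Legendrian loop permutes the clusters.

Let $G$ be a reduced plabic graph or a plabic fence. Its strands define a Legendrian representative $\Lambda_G$ of the plabic link $L_G$~\cite{STWZ}. It is known that $\Lambda_G$ is Legendrian isotopic to some $\Lambda_\beta$, with $Q_G$ the mutable part of a seed of $X(\beta)$. See~\cite{CGGS,CLSW} for reduced graphs and~\cite{SW,CW} for fences.

\begin{corollary}\label{cor:plabic}
Let each of $G,G'$ be a reduced plabic graph or a plabic fence.
\begin{enumerate}
\item If $\Lambda_G$ and $\Lambda_{G'}$ are Legendrian isotopic, then $Q_G$ and $Q_{G'}$ are mutation equivalent up to reversal.
\item If $L_G$ is smoothly isotopic to the positive $(k,N-k)$ torus knot, then $Q_G$ is mutation equivalent to the quiver of the Grassmannian $\Gr(k,N)$.
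\end{enumerate}
\end{corollary}

\begin{remark}
The number of points of $X(D)$ over a finite field is a normalization of the oriented ruling polynomial~\cite{HR}, which is a coefficient of the HOMFLY polynomial~\cite{Rut}. This is the invariant that Galashin and Lam~\cite{GL} compare with $Q_G$. Theorem~\ref{thm:isotopy} lifts its Legendrian invariance from the point count to the whole cluster structure.
\end{remark}

\subsection{Cobordisms and fillings}
A \emph{pinch} replaces two adjacent strands of opposite parity by a right cusp followed by a left cusp. A \emph{chain} is a sequence of fronts $D_0,\dots,D_r$ in which each front is obtained from the previous one by a move, by a pinch, or by deleting a small standard unknot. By definition, oriented \emph{decomposable} exact Lagrangian cobordisms from the link of $D_r$ to the link of $D_0$ are those presented by chains~\cite{EHK}. When $D_r$ is empty, the cobordism is a \emph{filling}. In Section~\ref{sec:moves} we attach to each chain an open embedding
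\begin{equation}\label{eq:iota}
\iota\colon X(D_r)\times H'\hookrightarrow X(D_0)\times H,
\end{equation}
where $H,H'$ are trivial factors. For a filling, $X(D_r)$ is a point, and the image of $\iota$ is the \emph{chart of the filling}.

All of our results follow from the next theorem, in which only the first front is assumed to be special.

\begin{theorem}\label{thm:chain}
Let $D_0,\dots,D_r$ be a chain such that $D_0$ is a cluster front and $X(D_r)\neq\emptyset$. Then $X(D_r)$ is irreducible, and $\iota$ maps $T(D_r)\times H'$ onto a cluster chart of $X(D_0)\times H$.
\end{theorem}

\begin{corollary}\label{cor:fillings}
Let $\Lambda$ be a Legendrian link with a cluster front $D$, for example $\Lambda=\Lambda_\beta$.
\begin{enumerate}
\item The chart of every oriented decomposable filling of $\Lambda$ is a cluster chart.
\item Suppose that $\Lambda'$ has a cluster front $D'$ and admits an oriented decomposable cobordism to $\Lambda$. Then, up to reversal, $Q(D')$ is a full subquiver of a quiver mutation equivalent to $Q(D)$.
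\end{enumerate}
\end{corollary}

\begin{remark}
Gao--Shen--Weng~\cite{GSW} proved results of this kind for their admissible cobordisms, which stay among closures of positive braids. Fillings given by Demazure weaves are treated in~\cite{CGGLSS}. Casals--Gao~\cite{CG} showed that every seed of a rainbow closure comes from some filling. For $(-1)$-closures of positive braids, the ruling, weave and Deodhar decompositions are compared in~\cite{ACHLLW}. The idea of reading cluster variables from the divisors in the complement of an open stratum is taken from the Deodhar geometry of~\cite{GLSBS,GLSB}.
\end{remark}

\section{Complexes and barcodes}\label{sec:complexes}

The material of this section goes back to Barannikov~\cite{Bar} and Henry--Rutherford~\cite{HR}. We give proofs because we need the statements in families.

\subsection{Families}
A \emph{family} $(S,d)$ is a variety $S$ together with a complex whose entries $d_{ij}$ are regular functions on $S$. A \emph{change of basis} is given by an even invertible upper triangular matrix with entries in $\C[S]$. Two families are \emph{equivalent} if they become equal after an isomorphism of their bases and a change of basis. Each of the rules (L), (C), (R) turns a family over $S$ into a new family whose base maps to $S$. The variety $X(D)$ is the base of the family obtained at the far right of $D$.

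\begin{lemma}\label{lem:split}
Let $p<q$. Suppose that $de_q\in F_p$, that $d_{pq}$ vanishes nowhere on $S$, and that $de_l\in F_{p-1}$ for all $l<q$. Then a change of basis splits the family as $V_0\oplus\langle e_p,e_q\rangle$, where $de_q=e_p$ and $V_0$ is a subcomplex spanned by the other basis vectors.
\end{lemma}
\begin{proof}
Replace $e_p$ by $de_q$, and let $\lambda$ be the coordinate function of the new $e_p$. For $l\neq p,q$, replace $e_l$ by $e_l-\lambda(de_l)e_q$. This changes nothing for $l<q$, so it is a change of basis. The new vectors $e_l$ with $l\neq p,q$ span $\ker\lambda\cap\ker(\lambda d)$, which is a subcomplex.
\end{proof}

For $q=p+1$, the hypothesis is just that $d_{p,p+1}$ vanishes nowhere. In that case $V_0$ is identified with the quotient in~(R).

\begin{lemma}\label{lem:gauge}
Each of the rules \textup{(L)}, \textup{(C)}, \textup{(R)} takes equivalent families to equivalent families, compatibly with the maps to the old bases.
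\end{lemma}
\begin{proof}
Let $e$ and $e'$ be two bases related by a change of basis. The claim is clear for (L).

The requirements in (C) and (R) say that $d$ is zero, respectively nonzero, on $F_{k+1}/F_{k-1}$. They do not depend on the basis. In (C), the parameter chooses a homogeneous line in $F_{k+1}/F_{k-1}$ different from $F_k/F_{k-1}$. The parameters of the same line with respect to $e$ and $e'$ are related by an invertible affine substitution over $\C[S]$. The two new bases then define the same flag, so they differ by a change of basis.

In (R), let $V_0$ be the subcomplex given by Lemma~\ref{lem:split} for the basis $e$. It projects to the quotient defined by $e'$. The matrix of this chain map is even and upper triangular with invertible diagonal, so the two quotients are equivalent.
\end{proof}

\subsection{Barcodes and strata}
Let $\pi$ be a pairing of the strands in which paired strands have opposite parity. The \emph{standard complex} of $\pi$ has $de_q=e_p$ and $de_p=0$ for each pair $p<q$.

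\begin{lemma}\label{lem:barcode}
A change of basis turns any complex into the standard complex of a unique pairing, its \emph{barcode}. If the barcode is constant in a family, the family is equivalent to a constant one.
\end{lemma}
\begin{proof}
For a standard complex, the number
\begin{equation}\label{eq:ranks}
r(i,j):=\rk\bigl(d\colon F_j\to V/F_i\bigr)
\end{equation}
counts the pairs $p<q$ with $p>i$ and $q\leq j$. This gives uniqueness. For existence, let $q$ be minimal with $de_q\neq0$, and let $p$ be minimal with $de_q\in F_p$. Apply Lemma~\ref{lem:split} and proceed by induction on the number of strands. In a family with constant barcode, $p$ and $q$ are constant, so the same argument applies.
\end{proof}

We regard a barcode as an involution and write $s_k$ for the transposition $(k,k+1)$. A left cusp adds a pair to the barcode. A right cusp requires that $k$ and $k+1$ be paired, and removes this pair. A crossing requires that $k$ and $k+1$ not be paired. It leaves the ranks $r(i,j)$ with $i,j\neq k$ unchanged, so it turns $\pi$ either into $s_k\pi s_k$ or into $\pi$. These two pairings are different. In the second case the crossing is called a \emph{switch}.

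\begin{proposition}\label{prop:strata}
Every nonempty stratum of $X(D)$ is isomorphic to $(\C^*)^s\times\C^b$ for some $b$, where $s$ is its number of switches.
\end{proposition}
\begin{proof}
We build the stratum from left to right. By Lemmas~\ref{lem:gauge} and~\ref{lem:barcode}, we may assume before each event that the family is constant and standard, with barcode $\pi$. Cusps, and crossings of strands of different parity, do not change the base.

At any other crossing, $z=0$ gives the barcode $s_k\pi s_k$. All values $z\neq0$ give one and the same barcode, because rescaling the pair that contains $e_k$ is an automorphism of the complex which rescales $z$. Hence the base is multiplied by $\C^*$ at a switch, and by $\C$ or by a point otherwise.
\end{proof}

The ranks~\eqref{eq:ranks} are lower semicontinuous. So if $X(D)$ is irreducible, the locus where a given slice has its generic barcode is open.

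\section{Legendrian isotopies}\label{sec:moves}

Two fronts represent Legendrian isotopic links if and only if they are connected by the following \emph{moves} and their inverses~\cite{Swi}.
\begin{enumerate}
\item[(M0)] Exchange the order of two consecutive events by a planar isotopy.
\item[(M1)] Add a kink to a strand $s$. That is, create strands $p<q$ at a left cusp next to $s$, let $s$ cross the nearer of them, and join $s$ to the other one at a right cusp.
\item[(M2)] Push a cusp across an adjacent strand $s$, so that $s$ crosses both strands $p<q$ of the cusp.
\item[(M3)] Replace three consecutive crossings $\sigma_k\sigma_{k+1}\sigma_k$ by $\sigma_{k+1}\sigma_k\sigma_{k+1}$.
\end{enumerate}
A move takes place in a vertical strip. We call a slice \emph{outer} if it does not lie between two events of the move. The two fronts have the same outer slices.

\subsection{The isomorphism attached to a move}
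The next result is a form of Chekanov's invariance theorem~\cite{Che}. What matters for us is its locality.

\begin{proposition}\label{prop:move}
Suppose that $D$ and $D'$ differ by a move. Then there is an isomorphism $X(D')\times H'\cong X(D)\times H$, with trivial factors $H,H'$, that preserves the barcodes on all outer slices. For \textup{(M0)} and \textup{(M3)}, both $H$ and $H'$ are points.
\end{proposition}
\begin{proof}
Let $(S,d)$ be the family on the left side of the strip. By Lemma~\ref{lem:gauge}, it suffices to show that the two families on the right side are equivalent over $S$, after one of them is multiplied by a trivial factor. We use the same letter for a strand and for its basis vector.

(M0). If neither event is a right cusp, the two families are equal. Suppose that one event is a right cusp. The other event does not affect whether the two strands of this cusp are paired, so both orders require them to be paired on the left side of the strip. Restrict to this open subset of $S$ and split off the pair by Lemma~\ref{lem:split}. In either order, the other event acts on the summand $V_0$ and the cusp deletes the pair.

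(M1). Let $V$ be the incoming complex. The two strands that cross have the same parity; let $z$ be the parameter. If the initial order is $(p,q,s)$, the crossing gives the basis $(p,\,s+zq,\,q)$. Since $d(s+zq)=ds+zp$, the right cusp requires $z\neq0$. The complex $V$ maps isomorphically to the quotient, with $s\mapsto-zq$. If the initial order is $(s,p,q)$, the crossing gives $(p+zs,\,s,\,q)$. Since $dq=(p+zs)-zs$, the right cusp again requires $z\neq0$. The quotient is $V$, with the basis vector $s$ replaced by $zs$. In both cases the base is multiplied by $\C^*$ and the complex changes by a diagonal change of basis.

(M2). Suppose first that the family before the two crossings is split as $V_0\oplus\langle p,q\rangle$, with $dq=p$ and $s\in V_0$. Let $z,z'$ be the parameters of the two crossings. One of them is zero for reasons of parity. We claim that the requirements amount to $z=0$, and that the resulting family is again split, with the same summand $V_0$ and with the pair on the other side of $s$.

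If the initial order is $(s,p,q)$, the first crossing gives $(p+zs,\,s,\,q)$. The coefficient of $s$ in $dq$ is now $-z$, so the second crossing requires $z=0$. It gives $(p,\,q+z's,\,s)$. Replacing $p$ by $p+z'ds$ is a change of basis that splits off the pair.

If the initial order is $(p,q,s)$, the first crossing gives $(p,\,s+zq,\,q)$. The coefficient of $p$ in $d(s+zq)$ is $z$, so again $z=0$. The second crossing gives $(s+z'p,\,p,\,q)$. Let $c$ be the coordinate function of $s$ on $V_0$. The map
\[
v\longmapsto v+z'c(v)\,p+z'c(dv)\,q\qquad(v\in V_0)
\]
is a chain map. It fixes the basis vectors below $s$, sends $s$ to $s+z'p$, and adds multiples of $q$ to the basis vectors above $s$. It therefore defines a change of basis that splits off the pair.

This proves the claim, and with it the case of a left cusp: the base is multiplied by $\C$ or by a point. Now consider a right cusp. Neither crossing changes the coefficient of the lower cusp strand in the differential of the upper one. So both fronts require this coefficient to be nonzero on the left side of the strip. We may then split off the pair by Lemma~\ref{lem:split} and apply the claim.

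(M3). Call the three basis vectors $e_1,e_2,e_3$. For both words, the three requirements together say that $d$ vanishes on the corresponding three-dimensional subquotient. The first word with parameters $(a,b,c)$ and the second word with parameters $(c,\,b+ac,\,a)$ both produce the basis
\[
\bigl(e_3+ce_2+(b+ac)e_1,\ \ e_2+ae_1,\ \ e_1\bigr).
\]
This substitution respects the parity conditions, so the two families are isomorphic.
\end{proof}

\subsection{Strata inside a move}
Call a move \emph{essential} if it is (M3), or if it is (M0) for two crossings. The following count is related to the invariance of the ruling polynomial~\cite{CP}.

\begin{proposition}\label{prop:count}
Suppose that $D$ and $D'$ differ by a move, and fix the barcodes on all outer slices.
\begin{enumerate}
\item If the move is not essential, then each of $X(D)$, $X(D')$ has at most one stratum with these barcodes.
\item If the move is essential, then each of $X(D)$, $X(D')$ has at most two such strata. The numbers of switches of all these strata have the same parity.
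\end{enumerate}
\end{proposition}
\begin{proof}
(1) The barcodes on the two sides of a cusp determine each other. This settles all moves with at most one crossing. For (M2), we saw that the first crossing only permutes the basis of a split family. So it is not a switch, and the barcode between the two crossings is determined as well.

(2) Let $\pi$ and $\pi'$ be the barcodes on the left and right sides of the strip. A stratum is determined by the set of crossings of the move that are not switches. If $\sigma$ is the product of the corresponding transpositions, then $\pi'=\sigma\pi\sigma^{-1}$.

For two commuting crossings with transpositions $s$ and $t$, we have $s\pi s\neq\pi$ and $t\pi t\neq\pi$. Hence the values of $\sigma$ that give $\pi'$ all lie in $\{1,st\}$ or all lie in $\{s,t\}$. Both claims follow.

For (M3), the differential vanishes on the three-dimensional subquotient, so each of the three strands is paired with a strand outside the triple. Therefore $\pi'$ determines $\sigma\in S_3$. Each element of $S_3$ is the product of at most two subwords of $sts$, and likewise of $tst$. The lengths of all these subwords have the parity of $\sigma$.
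\end{proof}

\subsection{Pinches}
Let $D'$ be obtained from $D$ by pinching strands $k,k+1$ on some slice. By Lemma~\ref{lem:split}, a right cusp followed by a left cusp restricts the family to the open set $\{d_{k,k+1}\neq0\}$ and changes it to an equivalent family. Lemma~\ref{lem:gauge} then gives an isomorphism
\begin{equation}\label{eq:pinch}
X(D')\cong\{d_{k,k+1}\neq0\}\subset X(D).
\end{equation}
This open set is a union of strata, and the isomorphism takes strata to strata. Deleting a small standard unknot, that is, a left cusp followed at once by a right cusp on the same strands, changes neither $X(D)$ nor its strata.

We define the embedding~\eqref{eq:iota} of a chain by composing these maps with those of Proposition~\ref{prop:move}, multiplying by trivial factors as needed.

\section{Cluster charts}\label{sec:charts}

Let $\Acal$ be a factorial cluster algebra defined by an ice quiver of full rank, and suppose that $\Spec\Acal$ is a variety. Let $H$ be a trivial factor. Put $Y=\Spec\Acal\times H$ and $R=\C[Y]$, a factorial ring. We consider primes of $R$ up to units.

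We use the following standard facts. Full rank is preserved by mutation~\cite{BFZ}, so every exchange polynomial has two distinct monomials. The units of $\Acal$ are the scalar multiples of Laurent monomials in the frozen variables, and the mutable cluster variables are irreducible~\cite[Theorem~1.3]{GLS}. Hence they are primes of $R$.

For a nonempty open set $O\subset Y$, let $\Div(O)$ be the set of primes whose zero loci are disjoint from $O$. Since $R$ is factorial,
\begin{equation}\label{eq:units}
\C[O]^*\cong R^*\times\Z^{\Div(O)}.
\end{equation}
If $O$ is affine, its complement has pure codimension one, so $O$ is the locus where the primes in $\Div(O)$ do not vanish.

\subsection{One mutation}
Fix a seed with mutable variables $x_1,\dots,x_n$ and an index $k$. Let $x_kx_k'=P_k$ be the exchange relation. Put
\[
R_k:=R[x_j^{-1}:j\neq k],
\]
and let $M_k$ be the linear span of the units of $R_k$. Thus $M_k$ is the Laurent polynomial ring in the variables $x_j$ with $j\neq k$, the frozen variables, and the torus coordinates of $H$.

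\begin{lemma}\label{lem:rankone}
The element $P_k$ is prime in $M_k$, and it generates the ideal $M_k\cap x_kR_k$. The orders of vanishing along $x_k$ and along $x_k'$ agree on the fraction field of $M_k$.
\end{lemma}
\begin{proof}
Let $t$ denote the affine coordinates of $H$. By the Laurent phenomenon~\cite{FZ}, $R_k$ lies in
\[
M_k[x_k^{\pm1},t]\cap M_k[x_k'^{\,\pm1},t].
\]
Comparing coefficients of powers of $x_k$ shows that this intersection is $M_k[x_k,x_k',t]$, which in turn lies in $R_k$. Hence $R_k/(x_k)\cong(M_k/P_k)[x_k',t]$. Since $x_k$ is prime, the first sentence follows. The same holds for $x_k'$. The primes $x_k$ and $x_k'$ are distinct, so each divides $P_k$ exactly once. Both orders of vanishing on $M_k$ therefore equal the multiplicity of $P_k$.
\end{proof}

The next result is the key step. It recognizes a mutation without any formula for the new chart.

\begin{proposition}\label{prop:flip}
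Let $U\subset Y$ be open, and let $T,T'\subset U$ be nonempty open subsets. Assume that
\begin{enumerate}
\item $T$ is a cluster chart;
\item $T'$ is isomorphic to a torus times an affine space;
\item each of $U\setminus T$ and $U\setminus T'$ is empty or irreducible;
\item the ranks of $\C[T]^*/\C^*$ and $\C[T']^*/\C^*$ have the same parity.
\end{enumerate}
Then $T'$ is a cluster chart. It is equal to $T$ or obtained from $T$ by one mutation.
\end{proposition}
\begin{proof}
By (3), each of $\Div(T)$ and $\Div(T')$ is obtained from $\Div(U)$ by adding at most one prime. By (4) and~\eqref{eq:units}, the two sets have the same size. Both $T$ and $T'$ are affine, so we are done if the sets are equal. Otherwise
\[
\Div(T)=\{x_1,\dots,x_n\},\qquad \Div(T')=\{x_j:j\neq k\}\cup\{y\},
\]
for some index $k$ and some prime $y\neq x_k$. We must show that $y=x_k'$.

By (2), $\C[T']$ is a polynomial ring over the span of its units. By~\eqref{eq:units}, this span is the Laurent polynomial ring $M_k[y^{\pm1}]$. Let $K$ be the fraction field of $M_k$. Then $\C[T']\otimes_{M_k}K$ is a polynomial ring over $K[y^{\pm1}]$, so its units have the form $cy^e$ with $c\in K^*$ and $e\in\Z$. The element $x_k$ is a unit of this ring, because $x_kx_k'=P_k\in K^*$. Thus $x_k=cy^e$.

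Let $v$ and $v'$ be the orders of vanishing along $x_k$ and $x_k'$. Lemma~\ref{lem:rankone} gives $v(c)=v'(c)$, and so
\[
1=v(x_k)-v'(x_k)=e\bigl(v(y)-v'(y)\bigr).
\]
Since $y$ is a prime different from $x_k$, we have $v(y)=0$. Hence $v'(y)\neq0$, that is, $y=x_k'$.
\end{proof}

\subsection{A chart determines the quiver}
Let $Y'=\Spec\Acal'\times H'$ be a second variety of the same kind as $Y$.

\begin{proposition}\label{prop:rigid}
Suppose that an open embedding $\iota\colon Y'\to Y$ maps a cluster chart onto the cluster chart $\{x_1\cdots x_n\neq0\}$. Then there is a subset $J\subset\{1,\dots,n\}$ with the following properties.
\begin{enumerate}
\item The image of $\iota$ is $\{x_j\neq0\text{ for all }j\in J\}$.
\item The $x_k$ with $k\notin J$ are, up to units, the mutable variables of the given seed of $\Acal'$. The mutable quiver of that seed agrees up to reversal with the full subquiver on the complement of $J$.
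\item Statement \textup{(2)} remains true after any sequence of mutations at vertices outside $J$, applied to both seeds.
\end{enumerate}
\end{proposition}
\begin{proof}
The image is affine and contains the chart, so it is obtained by inverting a subset of $\{x_1,\dots,x_n\}$. This defines $J$ and proves (1). The remaining variables are the primes that cut out the complement of the chart in $Y'$, so they form the given cluster of $\Acal'$ up to units.

Let $k\notin J$. The rings $R_k$ and $M_k$ and the ideal $x_kR_k$ are the same whether they are computed in $Y$ or in $Y'$. By Lemma~\ref{lem:rankone}, the two exchange polynomials at $k$ agree up to a unit of $M_k$. So the ratios of their two monomials agree up to inversion. It follows that the $k$-th columns of the two exchange matrices agree, in the mutable rows outside $J$, up to a sign $\varepsilon_k$. Skew-symmetry gives $\varepsilon_j=\varepsilon_k$ whenever $j$ and $k$ are adjacent. This proves (2).

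On both sides, the chart mutated at $k$ is the subset of $\Spec R_k$ where $P_k/x_k\neq0$. So $\iota$ matches the mutated charts, and (3) follows by induction.
\end{proof}

\section{Proofs of the main results}

\subsection{Braid fronts}
Let $\beta=\sigma_{i_1}\cdots\sigma_{i_\ell}$ have Demazure product $w_0$, and fix two opposite complete flags $E^0$ and $E$ in $\C^m$. The \emph{braid variety} $X(\beta)$ consists of the sequences of flags $E^0,E^1,\dots,E^\ell=E$ in which $E^{c-1}$ and $E^c$ differ exactly in the subspace of dimension $i_c$. Its \emph{Deodhar torus} is the open set where every $E^c$ has its generic position relative to $E$. We use the following result.

\begin{theorem}[{\cite{CGGLSS,GLSBS,GLSB}}]\label{thm:cited}
The variety $X(\beta)$ is smooth and irreducible, and $\C[X(\beta)]$ is the cluster algebra of an ice quiver of full rank. The Deodhar torus is the torus of a seed. The mutable variables of this seed are reduced equations of the irreducible components of the complement of the torus.
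\end{theorem}

These variables are prime, and inverting them gives a Laurent polynomial ring. So $\C[X(\beta)]$ is factorial by Nagata's criterion.

\begin{proof}[Proof of Proposition~\ref{prop:braid}]
After the left cusps, $d$ maps the span of the $t_i$ isomorphically onto the span of the $b_i$. Use it to identify the two spaces. Let $E$ be the flag defined by the $b_i$, and let $E^c$ be the flag defined by the $t_i$ after $c$ crossings of $\beta$. The cusps are nested, so $E^0$ is opposite to $E$. The crossings of $\beta$ impose no requirement, and the $c$-th parameter runs over all choices of $E^c$.

The remaining crossings have no parameters. They require that $dt_i\in\langle b_1,\dots,b_i\rangle$ for all $i$, that is, that $E^\ell=E$. The requirements at the right cusps then hold automatically. Thus $X(D_\beta)=X(\beta)$.

The barcode after $c$ crossings of $\beta$ records the relative position of $E^c$ and $E$, and all other barcodes are constant. So $T(D_\beta)$ is the Deodhar torus, and Theorem~\ref{thm:cited} applies.
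\end{proof}

\subsection{Chains}
\begin{proof}[Proof of Theorem~\ref{thm:chain}]
Multiplying by trivial factors, we may identify varieties $Y_i=X(D_i)\times H_i$, for $0\leq i\leq r$, with nested open subsets
\[
Y_r\subset\cdots\subset Y_1\subset Y_0=X(D_0)\times H .
\]
Since $Y_r$ is nonempty and $Y_0$ is irreducible, every $X(D_i)$ is irreducible. Put $T_i=T(D_i)\times H_i$. We show by induction that $T_i$ is a cluster chart of $Y_0$. This holds for $i=0$ because $D_0$ is a cluster front.

Suppose that $D_{i+1}$ is obtained from $D_i$ by a pinch or by deleting an unknot. By~\eqref{eq:pinch}, the strata of $Y_{i+1}$ are among those of $Y_i$. The dense stratum is the same for both, so $T_{i+1}=T_i$.

Now suppose that $D_i$ and $D_{i+1}$ differ by a move, so that $Y_i=Y_{i+1}$. By Proposition~\ref{prop:move}, the two fronts assign the same barcodes to the outer slices at every point. Let $U\subset Y_i$ be the open set where all of these barcodes are generic. It contains $T_i$ and $T_{i+1}$, and it is a union of strata for either front.

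If the move is not essential, Proposition~\ref{prop:count}(1) gives $T_i=U=T_{i+1}$.

If the move is essential, then $H_i=H_{i+1}$. By Proposition~\ref{prop:count}(2), each of $U\setminus T_i$ and $U\setminus T_{i+1}$ is empty or a single stratum, and the numbers of switches of $T(D_i)$ and $T(D_{i+1})$ have the same parity. By Proposition~\ref{prop:strata}, every stratum is a torus times an affine space, and the rank of the torus is the number of switches. All hypotheses of Proposition~\ref{prop:flip} now hold, so $T_{i+1}$ is a cluster chart.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:isotopy}]
A sequence of moves from $D$ to $D'$ is a chain for which $\iota$ is an isomorphism. By Theorem~\ref{thm:chain}, it maps the cluster chart $T(D')\times H'$ onto a cluster chart. Apply Proposition~\ref{prop:rigid}, in which $J$ is empty because $\iota$ is surjective.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fillings}]
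By adding moves, we may assume that the chain starts at $D$ and, in case (2), ends at $D'$. For a filling, $T(D_r)=X(D_r)$ is a point, so (1) is a special case of Theorem~\ref{thm:chain}. Part (2) follows from Theorem~\ref{thm:chain} and Proposition~\ref{prop:rigid}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:plabic}]
Part (1) follows from Proposition~\ref{prop:braid} and Theorem~\ref{thm:isotopy}.

For (2), let $G'$ be a reduced graph for the top cell of $\Gr(k,N)$. Its link is the $(k,N-k)$ torus knot~\cite{GLqt}. Both $\Lambda_G$ and $\Lambda_{G'}$ bound orientable exact Lagrangian surfaces~\cite{STWZ}, so they maximize the Thurston--Bennequin number~\cite{Cha}. A positive torus knot has a unique oriented Legendrian representative with this property~\cite{EH}, so (1) applies. The rectangular grid quiver of $\Gr(k,N)$ is connected and isomorphic to its opposite, so no reversal is needed.
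\end{proof}

\section{Problems and examples}

\subsection{Example: an obstruction to cobordisms}
The maximal Legendrian $(3,4)$ torus knot has a cluster front of type $E_6$, and the maximal Legendrian $(2,N)$ torus link has one of type $A_{N-1}$. A full subquiver of a quiver of mutation type $A$ is a disjoint union of quivers of mutation type $A$. By Corollary~\ref{cor:fillings}(2), there is no oriented decomposable cobordism from the first link to the second, however large $N$ is.

\subsection{Limits of the results}
Our argument identifies cluster variables and exchange polynomials. These do not distinguish a quiver from its opposite, which is why the quivers are compared only up to reversal.

\begin{problem}
Show that no reversal occurs in Theorem~\ref{thm:isotopy} for the fronts $D_\beta$, for instance by constructing a $2$-form on $X(D)$ that is compatible with all moves.
\end{problem}

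Corollary~\ref{cor:plabic} covers reduced graphs and plabic fences. We have not treated all the simple plabic graphs of~\cite{GL}, because we do not know in general that the faces account for all divisors in the complement of the open stratum.

\begin{problem}
Do two simple plabic graphs with Legendrian isotopic links always have mutation equivalent quivers?
\end{problem}

Finally, the charts in Corollary~\ref{cor:fillings} are defined from a presentation of the filling by a chain, so the proof says nothing about fillings that are not decomposable.

\begin{problem}
Does every oriented exact Lagrangian filling of $\Lambda_\beta$ give a cluster chart? Does every cluster chart of $X(\beta)$ arise as the open stratum of some front of $\Lambda_\beta$?
\end{problem}

\end{document}
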